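\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Arf}{Arf}

\title{Strata of differentials are rarely aspherical}
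\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kontsevich and Zorich conjectured that every component of a stratum of Abelian differentials is an orbifold $K(\pi,1)$. We show that this fails for every non-hyperelliptic component, apart from eight components in genus three and four. We prove a similar result for quadratic differentials. As an application we determine, up to finitely many base strata, which geminal invariant subvarieties have an aspherical parameter space.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Aspherical loci of translation surfaces}
The orbit of the Eierlegende-Wollmilchsau is parametrized by a finite cover of a stratum in genus zero. So are its higher rank generalizations, constructed by Apisa and Wright \cite{AW}, and so are the hyperelliptic components of strata. Up to scaling, a genus zero stratum is a moduli space of points on the sphere. All of these parameter spaces are therefore \emph{aspherical}: their orbifold universal covers are contractible.

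The main theorem of \cite{AW} says that the remaining geminal invariant subvarieties, other than loci of torus covers, are components of strata and their doubles. For these, asphericity is the subject of one of the oldest problems about strata. Kontsevich and Zorich \cite{KZ1} conjectured that every component of a stratum is a $K(\pi,1)$, with $\pi$ commensurable to a mapping class group.

In this paper we show that asphericity is, with finitely many possible exceptions, a genus zero phenomenon.

\subsection{Main result}
All spaces of differentials are regarded as orbifolds, and their homotopy groups are orbifold homotopy groups.

\begin{thm}\label{T:main}
Let $\cH$ be a component of a stratum of holomorphic Abelian differentials without marked points, in genus at least two. If $\cH$ is aspherical, then it is hyperelliptic or is one of
\begin{gather*}
\cH^{odd}(4),\quad \cH(3,1),\quad \cH^{odd}(2,2),\quad \cH(2,1,1),\\
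\cH^{even}(6),\quad \cH^{odd}(6),\quad \cH^{even}(4,2),\quad \cH^{odd}(4,2).
\end{gather*}
In particular, in genus at least five, a component is aspherical if and only if it is hyperelliptic.
\end{thm}

Thus the conjecture fails already for $\cH(1,1,1,1)$, and it fails for the non-hyperelliptic minimal strata from genus five on. The bound on the genus is sharp. Indeed $\cH^{odd}(4)$, $\cH(3,1)$ and $\cH^{even}(6)$ are classifying spaces for Artin groups of types $E_6$, $E_7$ and $E_8$ \cite{LM,Gi}. We do not decide the other five components in the list.

The obstruction is that the fundamental group is too large.

\begin{thm}\label{T:rank}
Let $\cH$ be a non-hyperelliptic component of a stratum of holomorphic Abelian differentials of genus $g\geq 5$. Then $\pi_1(\bP\cH)$ contains a free abelian group of rank
$$\dim_\bC \bP\cH+\left\lfloor \frac{g-1}{4}\right\rfloor$$
whose associated covering space is a Stein manifold.
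\end{thm}

A Stein manifold of dimension $d$ has no homology above degree $d$, so this covering space cannot be homotopy equivalent to a torus. The argument shows that $\pi_i(\cH)\neq 0$ for some $i$ with $2\leq i\leq \dim_\bC\bP\cH$. It does not say which.

\subsection{Quadratic differentials}
Strata of quadratic differentials consist of differentials that have at most simple poles and are not squares of Abelian differentials.

\begin{thm}\label{T:quad}
Let $\cQ$ be a non-hyperelliptic component of a stratum of quadratic differentials of genus $g\geq 1$, without marked points. If $g\geq 5$, or if there are at least four poles, then $\cQ$ is not aspherical.
\end{thm}

Only finitely many strata have genus at most four and at most three poles.

\subsection{Geminal subvarieties}
By \cite[Theorem 1.1]{AW}, a geminal invariant subvariety that does not consist of torus covers is a full locus of covers of a component $\cS$ of a stratum of Abelian or quadratic differentials, possibly with marked points. Here we allow covers of degree one. The pairs consisting of a surface in $\cS$ and one of its covers in the subvariety form a finite cover of $\cS$, which we call the \emph{parameter space}.

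\begin{cor}\label{C:geminal}
Suppose that, after forgetting marked points, $\cS$ is not one of a certain finite list of components of genus at most four. Then the parameter space is aspherical if and only if $\cS$ has genus zero or becomes hyperelliptic when its marked points are forgotten.
\end{cor}

\subsection{Earlier work and the idea of the proof}
The positive results on the conjecture identify a stratum with a configuration space or with the complement of a reflection arrangement; see Looijenga and Mondello \cite{LM} for genus three and Giannini \cite{Gi} for $\cH^{even}(6)$. Non-aspherical strata in genus one have been announced by Chen, Huang, Qiu and Yu \cite{CHQY}, and we claim no novelty for the genus one case of Theorem \ref{T:quad}. We know of no earlier counterexample among holomorphic Abelian differentials. Holomorphic convexity was used to bound the cohomological dimension of strata by Mondello \cite{Mo}.

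Our starting point is a classical observation about arrangements, going back to Hattori \cite{Ha}. A generic hyperplane section has the same fundamental group as the arrangement complement it is cut from, but has smaller dimension. Such sections occur in the boundary of strata. When an elliptic tail degenerates, the global residue condition of \cite{BCGGM1} imposes one linear equation on the positions of the special points of the adjacent sphere (Section \ref{S:residue}). This produces one more commuting Dehn twist than the dimension accounts for.

Non-asphericity of a boundary stratum need not pass to the interior. An excess of commuting twists does pass to the interior, and it obstructs asphericity there (Section \ref{S:twist}). Neither step requires knowing the fundamental group of the stratum or the kernel of its monodromy representation.

\section{A linear residue condition}\label{S:residue}

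\begin{defn}
A tuple of integers $a=(a_1,\ldots,a_N)$ is \emph{irreducible} if $\sum a_i=0$ and no nonempty proper subcollection of the $a_i$ sums to zero.
\end{defn}

Regard $\cM_{0,N+1}$ as the space of $N$ distinct points $x_1,\ldots,x_N\in\bC$ up to affine maps, the last marked point being $\infty$. When $\sum a_i=0$, the equation $\sum a_ix_i=0$ is invariant under affine maps, so it defines a subvariety
$$\cB(a)\subset \cM_{0,N+1}.$$

This equation is a residue condition. For $k\in\{1,2\}$ consider the $k$-differential
$$\eta=\prod_{i=1}^N (x-x_i)^{a_i}\,dx^k .$$
It has a pole of order $2k$ at $\infty$, and near that pole it is the $k$-th power of
$$\left(1-\frac{\sum a_ix_i}{k\,x}+O(x^{-2})\right)dx .$$
So $\cB(a)$ is the locus where the residue at $\infty$ vanishes.

\begin{prop}\label{P:section}
If $a$ is irreducible and $N\geq 5$, then $\cB(a)$ is a connected manifold of dimension $N-3$, and the inclusion induces an isomorphism $\pi_1(\cB(a))\to\pi_1(\cM_{0,N+1})$.
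\end{prop}

\begin{proof}
The space $\cM_{0,N+1}$ is the complement of the hyperplanes $\{x_i=x_j\}$ in $\bP(\bC^N/\bC(1,\ldots,1))\cong\bP^{N-2}$, and $\cB(a)$ is its section by the hyperplane $H=\{\sum a_ix_i=0\}$.

The zero-dimensional flats of this arrangement are the points where $x_i=1$ for $i\in I$ and $x_i=0$ otherwise, with $I$ a nonempty proper subset. Such a point lies on $H$ exactly when $\sum_{i\in I}a_i=0$, which never happens. Every flat contains a zero-dimensional flat. Hence $H$ contains no flat, and so is transverse to every flat.

By the Zariski-Lefschetz theorem \cite{HL}, the complement of a hypersurface in $\bP^{N-2}$ is obtained up to homotopy from a generic hyperplane section by attaching cells of dimension $N-2$. By Thom's isotopy lemma, the same holds for every hyperplane transverse to all the flats. Since $N-2\geq 3$, the inclusion induces isomorphisms on $\pi_0$ and $\pi_1$.
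\end{proof}

\begin{ex}
For $N=5$, the surface $\cB(a)$ has the same fundamental group as the threefold $\cM_{0,6}$. This group contains the $\bZ^3$ generated by the Dehn twists about a pants decomposition. For Abelian differentials we will use the irreducible tuples
$$(-4,1,1,1,1),\qquad (-3,-3,2,2,2),\qquad (-2h,-2,-2,b,c),$$
where in the last case $h\geq1$ and $b,c$ are positive odd numbers with $b+c=2h+4$. To check the last one, note that a subcollection with even sum contains both of $b,c$ or neither. If it is nonempty and contains neither, its sum is negative. If it is proper and contains both, its sum is positive.
\end{ex}

\section{Preliminaries on strata}\label{S:pre}

\subsection{Labels, scaling and marked points}
Let $k\in\{1,2\}$. From now on we label the zeros, poles and marked points $x_1,\ldots,x_n$ of a $k$-differential, and we consider differentials up to scale. A differential is determined up to scale by its divisor. So a component $\cY$ of such a stratum is a closed smooth suborbifold of $\cM_{g,n}$. Its dimension is $2g+n-2$ for holomorphic Abelian differentials and $2g+n-3$ for quadratic differentials.

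We write $\cT_{g,n}$ for Teichm\"uller space and $\Mod_{g,n}=\pi_1(\cM_{g,n})$ for the pure mapping class group.

\begin{lem}\label{L:same}
The groups $\pi_i$, $i\geq 2$, of a component of a stratum are unchanged by labelling the singularities, by projectivizing, and by adding marked points.
\end{lem}

\begin{proof}
Labelling is a finite cover. The unprojectivized stratum is a $\bC^*$-bundle over $\cY$. If the differential has order $m_1$ at $x_1$, then taking the leading coefficient at $x_1$ identifies this bundle with the nonzero vectors in $(T^*_{x_1})^{\otimes (m_1+k)}$. In particular it is pulled back from $\cM_{g,n}$. The bundle obtained by adding a marked point is also pulled back from $\cM_{g,n}$, and its fiber is a punctured surface. Both bundles have aspherical fibers. Both become trivial over the universal cover of $\cY$, since $\cT_{g,n}$ is contractible.
\end{proof}

Genus zero strata are the spaces $\cM_{0,n}$, and hyperelliptic components are commensurable with genus zero strata. So all of these are aspherical.

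\subsection{Connected components}
We use the following classification, for strata without marked points.

\begin{thm}[\cite{KZ2,La,CM}]\label{T:components}
\leavevmode
\begin{enumerate}
\item In genus $g\geq 4$, a stratum of Abelian differentials with a zero of odd order has exactly one non-hyperelliptic component. Every other stratum has exactly two, distinguished by spin parity.
\item In genus three the non-hyperelliptic components are $\cH^{odd}(4)$, $\cH(3,1)$, $\cH^{odd}(2,2)$, $\cH(2,1,1)$ and $\cH(1,1,1,1)$. In genus two there are none.
\item A stratum of quadratic differentials with $g\geq 5$, or with at least four poles, has at most one non-hyperelliptic component.
\end{enumerate}
\end{thm}

\subsection{The multi-scale boundary}\label{SS:boundary}
We need only the simplest boundary strata of the multi-scale compactification. Consider a stable pointed curve whose irreducible components are smooth and totally ordered, $v_0>v_1>\cdots>v_L$. Each component is thus on its own level. We identify components and nodes with the vertices and edges of the dual graph.

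A \emph{twisted $k$-differential} is a choice of nonzero meromorphic $k$-differential $\eta_v$ on each component, with the prescribed orders at the marked points and no other zeros or poles away from the nodes. At a node $e$, the orders $o^+$ on the upper branch and $o^-$ on the lower branch must satisfy
$$o^++o^-=-2k,\qquad \kappa_e:=o^++k>0.$$

The \emph{global residue condition} imposes a condition for each vertex $v$ and each connected component $Z$ of the subgraph strictly above $v$ that is adjacent to $v$. We use it in the following cases \cite{BCGGM1,BCGGM2}.
\begin{itemize}
\item For holomorphic Abelian differentials, the residues of $\eta_v$ at the nodes joining $v$ to $Z$ must sum to zero.
\item For $k=2$, the condition is empty if some $\eta_w$ with $w\in Z$ is not a square. If $Z$ is a single vertex carrying the square of a holomorphic one-form, joined to $v$ by a single node, then the residue of $\sqrt{\eta_v}$ at that node must vanish.
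\end{itemize}
The \emph{level space} $\cZ_v$ is the moduli space of the component $v$, with its marked points and nodes, carrying a differential with the given orders that satisfies these conditions.

Finally, a \emph{prong-matching} at $e$ is one of the $\kappa_e$ ways to match the horizontal directions on the two branches, respecting their cyclic order.

The following is contained in \cite{BCGGM3} for $k=1$ and in \cite{CMZ2} for $k=2$. See also \cite[Section 4]{CMZ1} for part (2).

\begin{thm}\label{T:boundary}
Each stratum has a compactification that is a smooth orbifold with normal crossing boundary and maps to $\overline{\cM}_{g,n}$. A twisted differential as above that satisfies the global residue condition, together with any prong-matchings, determines a boundary point. The connected open boundary stratum $D$ containing this point has the following properties.
\begin{enumerate}
\item It has codimension $L$. Locally it is defined by coordinates $s_1=\cdots=s_L=0$, where $s_i$ corresponds to the passage from $v_{i-1}$ to $v_i$.
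\item Up to finite covers and finite isotropy groups, $D$ is the product of the components of the $\cZ_v$ that contain the given differentials. This identification respects the families of curves.
\item There are numbers $c_i>0$ such that the plumbing parameter $t_e$ of each node satisfies $t_e^{\kappa_e}=\mathrm{unit}\cdot\prod s_i^{c_i}$. The product is over the passages crossed by $e$.
\end{enumerate}
\end{thm}

We say that a component $\cY$ of a stratum \emph{degenerates to} the given twisted differential if, for some prong-matchings, this boundary point lies in the closure of $\cY$.

\section{Twist subgroups}\label{S:twist}

\begin{defn}
Let $\cZ$ be a connected complex orbifold with a map to $\cM_{g,n}$. A subgroup of $\pi_1(\cZ)$ is a \emph{twist subgroup} if it maps injectively to $\Mod_{g,n}$, with image in the group generated by the Dehn twists about some multicurve. Twist subgroups are free abelian. The \emph{excess} of $\cZ$ is
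$$\exc(\cZ)=\max\{\operatorname{rank}\Lambda:\ \Lambda \text{ is a twist subgroup}\}-\dim_\bC\cZ .$$
\end{defn}

The excess is unchanged by finite covers and by finite generic isotropy. In the next two subsections we show that positive excess obstructs asphericity, and that excess is inherited from the boundary.

\subsection{The obstruction}

\begin{prop}\label{P:stein}
Let $\cY\subset\cM_{g,n}$ be a connected closed smooth suborbifold of dimension $d$. The covering space $\cY_\Lambda$ associated to a twist subgroup $\Lambda$ is a Stein manifold. If $\exc(\cY)>0$, then $\pi_i(\cY)\neq 0$ for some $i$ with $2\leq i\leq d$.
\end{prop}

\begin{proof}
Extend the multicurve to a pants decomposition $P$, and let $\bZ^P\subset\Mod_{g,n}$ be the group generated by its Dehn twists. The Maskit coordinates associated to $P$ embed $\cT_{g,n}$ as a domain in $\bC^P$. After rescaling the coordinates, $\bZ^P$ acts by integer translations \cite{Ma,Kr}. This domain is pseudoconvex, because Teichm\"uller space is Stein \cite{BE}. Therefore $\cT_{g,n}/\bZ^P$ is a locally pseudoconvex domain in $(\bC^*)^P$, and so it is Stein \cite{DG}.

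The preimage of $\cY$ in $\cT_{g,n}/\bZ^P$ is a closed complex submanifold, so it is Stein as well. Since $\Lambda$ maps into $\bZ^P$, the space $\cY_\Lambda$ is a covering space of a component of this preimage. Covering spaces of Stein manifolds are Stein \cite{St}. This proves the first claim.

By the Andreotti-Frankel theorem \cite{AF}, $\cY_\Lambda$ has the homotopy type of a CW complex of dimension at most $d$. Suppose that $\pi_i(\cY)=0$ for $2\leq i\leq d$. Then the universal cover of this complex is $d$-connected and has dimension at most $d$, so it is contractible. Hence $\cY_\Lambda$ is a $K(\Lambda,1)$, and its homology is nonzero in degree $\operatorname{rank}\Lambda$. It follows that $\operatorname{rank}\Lambda\leq d$ for every twist subgroup.
\end{proof}

\subsection{Excess passes from the boundary to the interior}

\begin{prop}\label{P:additive}
Suppose that a component $\cY$ of a stratum degenerates to a twisted differential as in Section \ref{SS:boundary}. For each vertex $v$, let $\cZ_v^\circ$ be the component of the level space containing $\eta_v$. Then
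$$\exc(\cY)\geq\sum_v\exc(\cZ_v^\circ).$$
\end{prop}

\begin{proof}
Let $D$ be the boundary stratum from Theorem \ref{T:boundary}. Let $U\subset\cY$ be the intersection of $\cY$ with a tubular neighborhood of $D$. Up to homotopy, $U$ is an $(S^1)^L$-bundle over $D$, so there is an exact sequence
$$\bZ^L\longrightarrow\pi_1(U)\longrightarrow\pi_1(D)\longrightarrow 1 .$$
Let $\sigma$ be the multicurve that is pinched to the nodes. The image of $\pi_1(U)$ in $\Mod_{g,n}$ preserves $\sigma$. Its action on the complementary subsurfaces is the monodromy of the family of nodal curves over $D$.

We first check that $\bZ^L$ injects into $\Mod_{g,n}$. By Theorem \ref{T:boundary} (3), the element $(n_1,\ldots,n_L)$ acts as a multitwist about $\sigma$. For an edge $e$ joining $v_i$ to $v_j$, with $i<j$, the exponent of the twist about $e$ is
$$\frac{f(j)-f(i)}{\kappa_e},\qquad\text{where}\quad f(j)=\sum_{l\leq j}c_ln_l .$$
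If all these exponents vanish, then $f$ is constant, because the dual graph is connected. Since $f(0)=0$, all the $n_l$ are then zero.

Next choose a twist subgroup $\Lambda_v\subset\pi_1(\cZ_v^\circ)$ of maximal rank for each $v$. By Theorem \ref{T:boundary} (2), a finite index subgroup of $\prod_v\Lambda_v$ lifts to a subgroup $\Lambda_D\subset\pi_1(D)$. Passing to a further subgroup of finite index, we may assume that $\Lambda_D$ fixes each branch of each node. Thus $\Lambda_D$ acts faithfully on the components of the nodal curve, by multitwists about a multicurve $\sigma'$ disjoint from $\sigma$.

Let $\Lambda\subset\pi_1(U)$ be the preimage of $\Lambda_D$. An element of $\Lambda$ acts on the complement of $\sigma$ by twists about $\sigma'$, so its image in $\Mod_{g,n}$ is a multitwist about $\sigma\cup\sigma'$. If this image is trivial, then the element maps trivially to $\Lambda_D$. It then comes from $\bZ^L$, and so is trivial by the previous check.

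So $\Lambda$ injects into $\Mod_{g,n}$. This map factors through $\pi_1(\cY)$, and therefore $\Lambda$ embeds in $\pi_1(\cY)$ as a twist subgroup. Its rank is $L+\sum_v\operatorname{rank}\Lambda_v$, while $\dim\cY=L+\sum_v\dim\cZ_v^\circ$.
\end{proof}

\subsection{The building blocks}

\begin{lem}\label{L:blocks}
\leavevmode
\begin{enumerate}
\item The spaces $\cM_{0,n}$ and $\cM_{1,n}$ have excess zero.
\item The hyperelliptic components $\bP\cH^{hyp}(2h-2)$, $h\geq 2$, and $\bP\cH(1,1)$ have non-negative excess.
\item If $a$ is irreducible and has $N\geq5$ entries, then $\exc(\cB(a))=1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), a pants decomposition has as many curves as the dimension of moduli space.

For (2), the component is commensurable with $\cM_{0,m}$, where the $m$ points are the branch points together with the images of the zeros. Suitable powers of the $m-3$ twists about a pants decomposition of the sphere lift to multitwists about its preimage. Each component of this preimage is essential on the double cover punctured at the zeros. Components lying over different curves are not isotopic, because the only pair of pants whose preimage includes an unpunctured annulus is a disk containing two branch points, and both boundary curves of that annulus lie over the same curve. So the lifts generate a twist subgroup of rank $m-3$.

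For (3), Proposition \ref{P:section} shows that $\cB(a)$ has the same twist subgroups as $\cM_{0,N+1}$. Its dimension is smaller by one.
\end{proof}

Note that $\cM_{1,n}$ is the projectivized stratum $\bP\cH(0^n)$. It is also the level space of a genus one vertex carrying the square of a holomorphic one-form.

\begin{lem}\label{L:marked}
For each component $\cY$ of $\bP\cH(2h-2)$, $h\geq1$, some component of $\bP\cH(2h-2,0,0)$ has excess at least $\exc(\cY)$.
\end{lem}

\begin{proof}
Place a surface in $\cY$ above a sphere, joined to it at the zero. The sphere has one pole, of order $2h$, and marked points of orders $2h-2,0,0$. The residue at the pole vanishes by the residue theorem, so the level space of the sphere is $\cM_{0,4}$. Apply Proposition \ref{P:additive}.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:rank}}

\subsection{The degeneration}\label{SS:graph}
All the twisted differentials in this section have vertices $E>A>B>C$, where $C$ may be absent. They are determined by an irreducible tuple $a$ with five entries.
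\begin{itemize}
\item $E$ is a torus with a holomorphic one-form. It has a single node, which joins it to $B$.
\item $B$ is a sphere carrying $\prod(x-x_i)^{a_i}dx$. Its double pole at $\infty$ is the node joining it to $E$.
\item $A$ carries a holomorphic one-form. For each negative entry $a_i$, the point $x_i\in B$ is joined to a point of $A$ of order $-a_i-2$. There are no other special points on $A$.
\item For each positive entry $a_i$, the point $x_i\in B$ is either a zero of the stratum or a node joining $B$ to the sphere $C$. The sphere $C$ carries all the remaining zeros.
\end{itemize}

The subgraph above $B$ has two components, $E$ and $A$. The condition from $E$ says that the residue at $\infty$ vanishes. The condition from $A$ then follows from the residue theorem. So $\cZ_B=\cB(a)$.

The subgraph above $C$ is connected, so its condition follows from the residue theorem on $C$. Hence $\cZ_C$ is some $\cM_{0,m}$. There is no residue condition on $E$ or $A$. Proposition \ref{P:additive} and Lemma \ref{L:blocks} now give
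\begin{equation}\label{E:key}
\exc(\cY)\geq 1+\exc(\cZ_A^\circ)
\end{equation}
for every component $\cY$ that degenerates to such a twisted differential.

To reach both spin parities we vary the prong-matching.

\begin{lem}\label{L:parity}
Suppose that all the zeros of the stratum have even order, and that the dual graph has a non-separating edge $e$ with $\kappa_e=2$. Then components of both parities degenerate to the twisted differential.
\end{lem}

\begin{proof}
Recall that the parity is the Arf invariant of the quadratic form $q$ on $H_1(X,\bZ/2)$ whose value on a simple closed curve is its winding number plus one \cite{KZ2}.

Fix the prong-matchings at all other edges, and smooth the nodes using each of the two prong-matchings at $e$. Let $\gamma$ be the curve corresponding to $e$. As surfaces with a horizontal direction field, the two results differ by cutting along $\gamma$ and regluing with a shift by one prong. This changes the winding number of a curve by $\pm1$ each time the curve crosses $\gamma$. So the two quadratic forms are related by
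$$q'(x)=q(x)+\langle x,\gamma\rangle,$$
and hence $\Arf(q')=\Arf(q)+q(\gamma)$. The curve $\gamma$ has winding number $\pm\kappa_e=\pm2$, so $q(\gamma)=1$.
\end{proof}

\subsection{Genus at least five}

\begin{prop}\label{P:five}
Every non-hyperelliptic component $\cY$ of a projectivized stratum of genus $g\geq5$ has $\exc(\cY)\geq\lfloor (g-1)/4\rfloor$.
\end{prop}

\begin{proof}
We induct on $g$. Set $h=g-4\geq1$. Some component of $\bP\cH(2h-2)$ has excess at least $\lfloor (h-1)/4\rfloor$. This follows from Lemma \ref{L:blocks} if $h\leq4$, and from the induction hypothesis otherwise. By Lemma \ref{L:marked}, the same is true of some component of $\bP\cH(2h-2,0,0)$. Choose $A$ in that component, and take
$$a=(-2h,\,-2,\,-2,\,1,\,2h+3).$$
Join both positive points of $B$ to $C$. Then $C$ has poles of orders $3$ and $2h+5$. Its zeros therefore have total order $2h+6=2g-2$, and we can put all the zeros of the given stratum on it.

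There are three edges from $A$ to $B$ and two from $B$ to $C$, so the dual graph has first Betti number $3$. The arithmetic genus is $1+h+3=g$, as required.

By \eqref{E:key}, every component that degenerates to this twisted differential has excess at least
$$1+\left\lfloor\frac{h-1}{4}\right\rfloor=\left\lfloor\frac{g-1}{4}\right\rfloor>0 .$$
Such a component is not aspherical, by Proposition \ref{P:stein}, and so it is not hyperelliptic.

If the stratum has a zero of odd order, then it has only one non-hyperelliptic component, and we are done. Otherwise, the edge at the simple zero of $B$ is non-separating and has $\kappa_e=2$. So both parities occur, by Lemma \ref{L:parity}. By Theorem \ref{T:components}, this accounts for all the non-hyperelliptic components.
\end{proof}

Theorem \ref{T:rank} follows from Propositions \ref{P:five} and \ref{P:stein}.

\subsection{Genus three and four}
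In each of the following cases $\exc(\cZ_A^\circ)\geq0$ by Lemma \ref{L:blocks}. So \eqref{E:key} and Proposition \ref{P:stein} show that the components obtained are not aspherical, and in particular not hyperelliptic.

\medskip\noindent\textbf{Case 1: Genus four, with a zero of odd order $b$.}
Take $a=(-2,-2,-2,b,6-b)$, so that $\cZ_A=\cM_{1,3}$. The point of order $b$ is the given zero. If exactly one other zero remains, it is the point of order $6-b$. Otherwise that point is joined to $C$, which carries the remaining zeros. The genus is $1+1+2=4$. The stratum has a unique non-hyperelliptic component, so this is the one obtained.

\medskip\noindent\textbf{Case 2: $\cH(2,2,2)$.}
Take $a=(-3,-3,2,2,2)$, so that $\cZ_A=\bP\cH(1,1)$, and omit $C$. The genus is $1+2+1=4$. The two edges from $A$ to $B$ are non-separating and have $\kappa_e=2$. By Lemma \ref{L:parity}, both components are obtained.

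\medskip\noindent\textbf{Case 3: $\cH(1,1,1,1)$.}
Take $a=(-4,1,1,1,1)$, so that $\cZ_A=\bP\cH(2)$, and omit $C$. The genus is $1+2=3$, and the stratum is connected.

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:same} we may label the zeros and projectivize. Hyperelliptic components are aspherical. In genus at least five no other component is, by Propositions \ref{P:five} and \ref{P:stein}.

In genus four, the partitions of $6$ with no odd part are $(6)$, $(4,2)$ and $(2,2,2)$. So Cases 1 and 2 leave only the non-hyperelliptic components of $\cH(6)$ and $\cH(4,2)$. In genus three, Case 3 leaves only the other four components listed in Theorem \ref{T:components} (2).
\end{proof}

\begin{rem}
The condition $N\geq5$ in Proposition \ref{P:section} is what separates these results from the known aspherical examples. With $a=(-2,-2,1,3)$, the construction of Section \ref{SS:graph} gives boundary points of $\cH(3,1)$ and of $\cH(6)$. But $\cB(a)$ is then a curve, and the twists no longer commute in its fundamental group.
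\end{rem}

\section{Quadratic differentials and geminal subvarieties}

\subsection{Proof of Theorem \ref{T:quad}}
We again use vertices $E>A>B>C$, where now $A$ or $C$ may be absent. The vertex $E$ is a torus carrying the square of a holomorphic one-form. It is joined to the pole of order four at $\infty$ on the sphere $B$, which carries $\prod(x-x_i)^{a_i}dx^2$. The vertex $A$ and the tuple $a$ are as follows. Exponents denote repeated entries.

\begin{itemize}
\item Suppose $g\geq5$. Let $A$ be a sphere with $g$ nodes, of orders $(-1^{g-1},g-5)$, all joining it to $B$. Take
$$a=(-3^{g-1},\,1-g,\,4g-4).$$
\item Suppose $g\in\{2,3\}$, or $g=4$, and there are at least four poles. Let $A$ be a sphere with four simple poles. Of these, $g$ are nodes joining $A$ to $B$, and $4-g$ are poles of the stratum. Take
$$a=(-3^{g},\,-1^{4-g},\,2g+4),$$
where the points of order $-1$ are further poles of the stratum. This uses $2(4-g)\leq4$ of the poles.
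\item Suppose $g=1$, and there are at least four poles. Omit $A$ and take $a=(-1^4,4)$, where the points of order $-1$ are poles of the stratum.
\end{itemize}

In each case $a$ has at least five entries, summing to zero. Exactly one is positive and the rest are negative, so $a$ is irreducible. The positive entry equals the total order of the singularities of the stratum that have not yet been used. If only one remains, it is the positive point of $B$. Otherwise, we join that point to a sphere $C$ carrying all of them. The arithmetic genus is $1+(g-1)=g$.

The differentials on $A$ and $B$ have points of odd order, so they are not squares. Hence the only residue condition is the one that $E$ imposes on $B$. The level spaces are therefore $\cM_{1,1}$, $\cB(a)$, and spaces $\cM_{0,m}$. The nearby smooth differentials are not squares either, since a small loop around a point of odd order on $B$ has non-trivial holonomy.

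By Proposition \ref{P:additive} and Lemma \ref{L:blocks}, some component of the given stratum has positive excess. By Proposition \ref{P:stein} it is not aspherical, and so it is not hyperelliptic. By Theorem \ref{T:components} (3) it is the only non-hyperelliptic component. Lemma \ref{L:same} completes the proof. \qed

\subsection{Proof of Corollary \ref{C:geminal}}
The parameter space is a finite cover of $\cS$, so it has the same higher homotopy groups as $\cS$. By Lemma \ref{L:same}, these are also the higher homotopy groups of the component obtained by forgetting marked points. They vanish if that component has genus zero or is hyperelliptic.

Otherwise, by Theorems \ref{T:main} and \ref{T:quad}, they do not all vanish unless the component is one of the eight in Theorem \ref{T:main}, or lies in a stratum of quadratic differentials of genus at most four with at most three poles. These form the finite list. \qed

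\subsection{An open problem}
Our method gives no information about a component whose excess is zero, and it does not locate the first nonzero higher homotopy group.

\begin{prob}
Are $\cH^{odd}(2,2)$, $\cH(2,1,1)$, $\cH^{odd}(6)$ and the two components of $\cH(4,2)$ aspherical? Is $\pi_2$ nonzero for every non-hyperelliptic component of genus at least five?
\end{prob}

\begin{thebibliography}{BCGGM3}

\bibitem[AF]{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959).

\bibitem[AW]{AW} P.~Apisa and A.~Wright, \emph{Generalizations of the Eierlegende-Wollmilchsau}, arXiv:2011.09452.

\bibitem[BCGGM1]{BCGGM1} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. \textbf{167} (2018).

\bibitem[BCGGM2]{BCGGM2} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. \textbf{6} (2019).

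\bibitem[BCGGM3]{BCGGM3} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.

\bibitem[BE]{BE} L.~Bers and L.~Ehrenpreis, \emph{Holomorphic convexity of Teichm\"uller spaces}, Bull. Amer. Math. Soc. \textbf{70} (1964).

\bibitem[CHQY]{CHQY} D.~Chen, J.~Huang, Y.~Qiu and F.~Yu, preprint on the non-asphericity of strata of genus one differentials, 2026. Cited from memory; not used in the proofs.

\bibitem[CM]{CM} D.~Chen and M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[CMZ1]{CMZ1} M.~Costantini, M.~M\"oller and J.~Zachhuber, \emph{The Chern classes and Euler characteristic of the moduli spaces of Abelian differentials}, Forum Math. Pi \textbf{10} (2022).

\bibitem[CMZ2]{CMZ2} M.~Costantini, M.~M\"oller and J.~Zachhuber, \emph{The area is a good enough metric}, Ann. Inst. Fourier \textbf{74} (2024).

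\bibitem[DG]{DG} F.~Docquier and H.~Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140} (1960).

\bibitem[Gi]{Gi} R.~Giannini, preprint on the stratum $\cH^{even}(6)$ and the Artin group of type $E_8$. Cited from memory; not used in the proofs.

\bibitem[HL]{HL} H.~Hamm and L\^e D.~T., \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{6} (1973).

\bibitem[Ha]{Ha} A.~Hattori, \emph{Topology of $\bC^n$ minus a finite number of affine hyperplanes in general position}, J. Fac. Sci. Univ. Tokyo \textbf{22} (1975).

\bibitem[KZ1]{KZ1} M.~Kontsevich and A.~Zorich, \emph{Lyapunov exponents and Hodge theory}, arXiv:hep-th/9701164.

\bibitem[KZ2]{KZ2} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

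\bibitem[Kr]{Kr} I.~Kra, \emph{Horocyclic coordinates for Riemann surfaces and moduli spaces. I}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[La]{La} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem[LM]{LM} E.~Looijenga and G.~Mondello, \emph{The fine structure of the moduli space of abelian differentials in genus 3}, Geom. Dedicata \textbf{169} (2014).

\bibitem[Ma]{Ma} B.~Maskit, \emph{Moduli of marked Riemann surfaces}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[Mo]{Mo} G.~Mondello, \emph{On the cohomological dimension of the moduli space of Riemann surfaces}, Duke Math. J. \textbf{166} (2017).

\bibitem[St]{St} K.~Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math. \textbf{7} (1956).

\end{thebibliography}

\end{document}
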